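# The Oprea–Pandharipande conjecture for K3 surfaces of every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F_{2\ell}$ be the moduli space of quasi-polarized K3 surfaces of degree $2\ell$. For every $\ell$ we prove that its tautological Chow ring satisfies $\mathsf R^{17}=\mathbb Q\lambda^{17}$ and $\mathsf R^{18}=\mathsf R^{19}=0$, as conjectured by Oprea and Pandharipande. This was known only for $\ell=1$. We prove the conjecture for all polarization lattices of rank at most six, and we answer Petersen's question on the pure cohomology in degree 34.

## 1. Introduction

Let $\Gamma$ be an even lattice of signature $(1,19-d)$. Let $\mathcal F_\Gamma$ be the $d$-dimensional moduli space of $\Gamma$-polarized K3 surfaces, identified with an arithmetic quotient by the period map, and let $\lambda$ be its Hodge class. Chow groups have rational coefficients.

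The tautological ring $\mathsf R^*(\mathcal F_\Gamma)\subset \mathrm{CH}^*(\mathcal F_\Gamma)$ was introduced by Marian, Oprea and Pandharipande [MOP]. We use the canonical normalization of Pandharipande and Yin, who proved that the ring is generated by Noether–Lefschetz cycles [PY]; see also [COP, §2]. The analogue of Faber's socle and vanishing conjectures is the following [COP, Conjecture 2].

**Conjecture (Oprea–Pandharipande, 2015).** If $d>3$, then $\mathsf R^{d-2}(\mathcal F_\Gamma)\cong\mathbb Q$ and $\mathsf R^{d-1}(\mathcal F_\Gamma)=\mathsf R^{d}(\mathcal F_\Gamma)=0$.

### Previous results

- Van der Geer and Katsura [GK] proved $\lambda^{17}\ne0$ and $\lambda^{18}=0$ on $\mathcal F_{2\ell}$.
- Petersen [Pe] proved that $\mathsf R^{18}(\mathcal F_{2\ell})$ and $\mathsf R^{19}(\mathcal F_{2\ell})$ vanish in cohomology. He asked whether $W_{34}H^{34}(\mathcal F_{2\ell})$ is one-dimensional. The cohomological socle question is also raised in [PY].
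- In Chow, Canning and Kong [CK] proved the conjecture for elliptic K3 surfaces. Canning, Oprea and Pandharipande [COP] proved it for $\mathcal F_2$.

The last two proofs compute the whole Chow ring from a unirational presentation. No such presentation exists for large $\ell$, when $\mathcal F_{2\ell}$ is of general type.

### New results

**Theorem A.** *For every $\ell\ge1$,*
$$\mathsf R^{17}(\mathcal F_{2\ell})=\mathbb Q\lambda^{17}\neq0,\qquad \mathsf R^{18}(\mathcal F_{2\ell})=\mathsf R^{19}(\mathcal F_{2\ell})=0 .$$
*More generally, the conjecture holds for every $\Gamma$ of rank at most $6$, and its vanishing part holds for every $\Gamma$ of rank at most $9$.*

In particular, every Noether–Lefschetz surface $Z\subset\mathcal F_{2\ell}$ satisfies
$$[Z]=\frac{\int_{\overline Z}\lambda^2}{\int_{\overline{\mathcal F}_{2\ell}}\lambda^{19}}\;\lambda^{17}$$
in the Chow group, where the degrees are taken on the Baily–Borel compactification.

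Theorem A follows from a statement about lattices. Let $L$ be an even lattice of signature $(n,2)$, and let $X_L$ be the quotient of its period domain by the stable orthogonal group. Let $\mathrm{Heg}^*(X_L)\subset\mathrm{CH}^*(X_L)$ be the ring spanned by the Heegner cycles $Z(T,\phi_\mu)$ of §2.1.

**Theorem B.** *Suppose $L$ is a primitive sublattice of an even unimodular lattice of rank $N$.*

1. *If $n\ge10$ and $N\le 2n$, then $\mathrm{Heg}^{n-1}(X_L)=\mathrm{Heg}^n(X_L)=0$.*
2. *If $n\ge14$ and $N\le2n-2$, then $\mathrm{Heg}^{n-2}(X_L)=\mathbb Q\lambda^{n-2}\ne0$.*

This also covers the period spaces of cubic fourfolds and of polarized hyperkähler varieties of types $K3^{[k]}$ and OG10. In cohomology no condition on the level is needed.

**Theorem C.** *Let $X$ be a connected congruence quotient of the period domain of a rational quadratic space of signature $(n,2)$, with $n\ge9$. Then $W_{2n-4}H^{2n-4}(X,\mathbb Q)=\mathbb Q\lambda^{n-2}\neq0$.*

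Taking $n=19$ answers Petersen's question.

### Scope

As in [COP, §2], a Noether–Lefschetz cycle is the image of the whole moduli space of K3 surfaces polarized by a given abstract lattice. Such a cycle can be reducible. Whether its individual components lie in the span of Heegner cycles is an open question [LY], and Theorems A and B make no claim about them. Theorem C covers them in cohomology.

We do not settle the Chow conjecture in all ranks, and as literally stated it fails for $d=4$. Take $\Gamma^\perp(-1)=U\oplus\langle2\rangle^3\oplus\langle-14\rangle$, with $U$ the hyperbolic plane. The form $x^2+y^2+z^2-7w^2$ is anisotropic, so the Baily–Borel boundary is finite. Ampleness then gives $\lambda^3\ne0$.

### Method

Special cycles are the Fourier coefficients of Siegel modular forms. These forms are locally theta series, but for an *incoherent* collection of quadratic spaces in Kudla's sense. In large genus we show that the relevant cusp forms would have to come from a global quadratic space, which is impossible. This reduces the conjecture to powers of $\lambda$ on special subvarieties of dimension at least $\lfloor n/2\rfloor$ (§3).

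Those powers vanish in dimensions $0$ and $1$ (§4). In dimension $2$ we find a relation on fourfolds by a residue computation and propagate it to higher dimension (§5).

The use of Arthur's classification to detect theta lifts comes from Bergeron, Millson and Mœglin [BMM]. The square-integrability of holomorphic forms of small weight, and the link between binary theta series and holomorphic 2-forms, were studied by Weissauer [We1, We2].

## 2. Background

### 2.1. Special cycles

Let $V$ be a rational quadratic space of signature $(n,2)$. Put $m=n+2$ and $V_f=V\otimes\mathbb A_f$. For $x\in V^t$ put $Q(x)=\frac12((x_i,x_j))$.

Let $X_K$ be the Shimura variety of $\mathrm{GSpin}(V)$ of neat level $K$. We work in $\varinjlim_K\mathrm{CH}^*(X_K)\otimes\mathbb C$. The transition maps are injective, so identities in the limit hold at finite level.

A subspace $V'\subset V$ of signature $(n',2)$, together with a Hecke translation, gives a finite map $i:X'_{K'}\to X_K$ with $i^*\lambda=\lambda$. We call $i_*1$ a *special cycle* of dimension $n'$. Let $\mathrm{SC}^t=\mathrm{SC}^t(V)$ be spanned by the products $\lambda^{t-j}Z$, with $Z$ special of codimension $j\le t$. The maps $i_*$ send such classes to such classes.

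Equivalently, $\mathrm{SC}^t$ is spanned by Kudla's weighted cycles $Z(T,\phi)$, where $T\ge0$ is a rational symmetric $t\times t$ matrix and $\phi\in\mathcal S(V_f^t)$ is a Schwartz function [Ku2]. On the identity component,
$$Z(T,\phi)=(-\lambda)^{t-\operatorname{rk}T}\sum_x\phi(x)\,[x^\perp].$$
The sum is over tuples with $Q(x)=T$ and positive definite span, modulo the arithmetic group. The group $\mathrm{SO}(V_f)$ acts on $\mathrm{SC}^t$ through $\phi$ and commutes with multiplication by $\lambda$.

For an even lattice $L\subset V$ and $\mu\in(L^\vee/L)^t$, let $\phi_\mu$ be the characteristic function of $\mu+\widehat L^t$. The Heegner cycles $Z(T,\phi_\mu)$ descend to $X_L$. They span a ring by the product formula of [YZZ].

Let $G_t$ be $\mathrm{Sp}_{2t}$ if $m$ is even, and its metaplectic cover if $m$ is odd. Weil representations are formed with the standard additive character $\psi$. We write $V'_v$ for a completion of $V'$.

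**Modularity** (Borcherds, Zhang, Yuan–Zhang–Zhang [YZZ], Bruinier–Raum [BR]). *For $1\le t\le n$ and every linear functional $\beta$ on $\mathrm{SC}^t$, the series*
$$Z_\beta(\phi)=\sum_T\beta(Z(T,\phi))\,q^T$$
*is a holomorphic Siegel modular form of genus $t$ and weight $m/2$. The map $\phi\mapsto Z_\beta(\phi)$ is $G_t(\mathbb A_f)$-equivariant.*

For fixed $\phi$ these forms lie in a finite-dimensional space. Thus $Z(\phi)=\sum Z(T,\phi)q^T$ is a modular form with values in a finite-dimensional subspace of $\mathrm{SC}^t$.

If $V=V'\oplus W$ with $W$ positive definite, and $\theta$ denotes the theta series of $W$, then [YZZ]
$$i^*Z(\phi'\otimes\phi_W)=Z(\phi')\,\theta(\phi_W).\tag{1}$$
Write $\beta\lambda$ for the functional $z\mapsto\beta(\lambda z)$. Directly from the definition, Siegel's operator satisfies
$$\Phi Z_\beta(\phi)=-Z_{\beta\lambda}(\phi(\cdot,0)).\tag{2}$$
Hence all $Z_\beta(\phi)$ are cuspidal exactly when $\beta$ kills $\lambda\mathrm{SC}^{t-1}$.

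The cusp forms of genus $t$ and weight $m/2$, of all levels, form an orthogonal sum of irreducible $G_t(\mathbb A_f)$-modules $\pi$. We use the same letter for the automorphic representation generated by $\pi$. Using the Petersson product, define
$$\sigma_\pi=\operatorname{span}\{\langle Z(\phi),g\rangle:\phi\in\mathcal S(V_f^t),\ g\in\pi\}\subset\mathrm{SC}^t.$$
A functional killing $\lambda\mathrm{SC}^{t-1}$ and every $\sigma_\pi$ has $Z_\beta=0$. Therefore
$$\mathrm{SC}^t=\lambda\mathrm{SC}^{t-1}+\sum_\pi\sigma_\pi.\tag{3}$$

### 2.2. Automorphic results

In the Weil representation of a quadratic space $W$, the Siegel Levi acts by
$$\phi(x)\mapsto\xi_W(\det a)\,|\det a|^{\dim W/2}\phi(xa).$$
Here $\xi_W=\chi_W$ in even dimension and $\xi_W=\chi_W\gamma$ in odd dimension, where $\chi_W$ is the quadratic discriminant character and $\gamma$ is the genuine character attached to $\psi$. We have $\xi_{W\oplus W'}=\xi_W\xi_{W'}$.

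For odd $m$, parabolic induction, Satake parameters $c(\pi_p)$ and $L$-functions on $G_t$ are normalized using $\gamma$. Let $[b]$ be the multiset $\{p^{(b-1)/2},p^{(b-3)/2},\dots,p^{(1-b)/2}\}$. In (A1)–(A3), all quadratic spaces have dimension congruent to $m$ modulo $2$.

**(A1) Local theta correspondence** [Ku1, GT, Ra1]. The maximal $\pi_p$-isotypic quotient of $\mathcal S(V_p^t)$ is $\pi_p\otimes\Theta(\pi_p)$. The $\mathrm O(V_p)$-module $\Theta(\pi_p)$ has finite length. If it is nonzero, its maximal semisimple quotient $\theta(\pi_p)$ is irreducible and determines $\pi_p$.

For unramified data, the image of the standard spherical function is a Hecke eigenvector for $\mathrm O(V_p)$. Its parameter $c_p$ satisfies
$$c_p=\chi_V(p)c(\pi_p)\cup[m-1-2t]\quad\text{if }2t<m,$$
$$\chi_V(p)c(\pi_p)=c_p\cup[2t+1-m]\quad\text{if }2t\ge m.$$

**(A2) Conservation** [SZ]. Suppose an irreducible representation of $G_t(\mathbb Q_p)$ is a quotient of the Weil representations of $W$ and $W'$. If $\chi_W=\chi_{W'}$ and $\dim W+\dim W'<4t+4$, then $W$ and $W'$ are Witt equivalent.

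If irreducible representations $\sigma$ and $\sigma\otimes\det$ of $\mathrm O(V_p)$ both occur in the correspondence with $G_t$, then $2t\ge m$.

**(A3) Poles** ([KR2, Mo], in the form of [JW, §2] and [Wu, §§3–4]). Let $\pi$ be an irreducible cuspidal representation of $G_t(\mathbb A)$ and $\chi$ a quadratic Hecke character, possibly trivial. Suppose that one of the following has a pole at $s_0\ge1$:

- the partial $L$-function $L^S(s,\pi\times\chi)$;
- the Eisenstein series on $G_{t+1}$ induced from $\chi|\cdot|^s\otimes\pi$.

Then $\pi$ has a nonzero theta lift to a rational quadratic space $W$ with $\chi_W=\chi$ and $\dim W\le2t+2-2s_0$. In particular $\pi$ *comes from* $W$, by which we mean that $\pi_v$ is a quotient of the Weil representation of $W_v$ at every place.

**(A4) Arthur parameters** ([Ar], and [GI, Theorem 1.1] for odd $m$). For $\pi$ as in (A3), there are self-dual unitary cuspidal representations $\tau_i$ of $\mathrm{GL}_{n_i}(\mathbb A)$ and positive integers $b_i$ such that
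$$\sum_i n_ib_i\le2t+1,\qquad c(\pi_p)=\bigcup_i c(\tau_{i,p})\otimes[b_i]\quad\text{for almost all }p.$$
The inputs left open in [Ar] are supplied by [AGIKMS] and [HD].

We also use three theorems of Jacquet and Shalika [JS]. Entries of $c(\tau_{i,p})$ have absolute value strictly between $p^{-1/2}$ and $p^{1/2}$. Isobaric sums are determined by almost all their Satake parameters. Finally, $L^S(s,\tau_i)$ has no zeros in $\operatorname{Re}s\ge1$.

**(A5) Genus one.** Cusp forms of a fixed weight at least $3$ form a multiplicity-free $G_1(\mathbb A_f)$-module [Ram, Wa]. Its constituents are tempered at almost all primes, by Deligne's theorem and the Shimura correspondence.

**Lemma 2.1.** *Suppose in (A4) that $b_1=\max_i b_i$ and that $\tau_1$ is a character. Then $\pi$ comes from a rational space $W$ with $\chi_W=\tau_1$ and $\dim W\le2t+1-b_1$.*

*Proof.* We have
$$L^S(s,\pi\times\tau_1)=\prod_i\prod_{j=0}^{b_i-1}L^S\Big(s-\frac{b_i-1}2+j,\ \tau_i\otimes\tau_1\Big).$$
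At $s=(b_1+1)/2$ all arguments on the right are at least $1$. No factor vanishes, and one is $\zeta^S$ at its pole. Apply (A3). ∎

## 3. Divisibility by the Hodge class

Say that a cuspidal representation $\pi$ of $G_t(\mathbb A)$ has *type $V$* if it is generated by a holomorphic form of weight $m/2$ and each $\pi_p$ is a quotient of $\mathcal S(V_p^t)$. When $Z_\beta$ has cuspidal image, all constituents of that image have type $V$.

**Lemma 3.1.** *Let $2t\ge m$. A representation of type $V$ cannot come from a rational space $W$ with $\chi_W=\chi_V$, $\dim W\equiv m\pmod 2$ and $\dim W\le m$.*

*Proof.* Suppose it does, and let $(u,v)$ be the signature of $W$. By (A2), $V\oplus(-W)$ is hyperbolic at every finite prime. It therefore contains an even unimodular lattice, so
$$u-v\equiv n-2=m-4\pmod8.$$
Since $u-v\le m$, we get $u-v\le m-4$. Together with $u+v\le m$, this gives $u\le m-2$.

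By the theory of joint harmonics [Ho, KV], some $\widetilde{\mathrm U}(t)$-type of $\pi_\infty$ has highest weight
$$\tfrac{u-v}{2}(1,\dots,1)+(a_1,\dots,a_t),$$
where the positive $a_i$ form a partition whose first two columns have total length at most $u$.

But $\pi_\infty$ is a lowest weight module of scalar weight $m/2$, so all entries of this highest weight are at least $m/2$. Hence every $a_i\ge2$. Thus $2t\le u\le m-2$, a contradiction. ∎

**Proposition 3.2.** *If $m/2\le t<n$, then $\lambda\mathrm{SC}^t=\lambda^2\mathrm{SC}^{t-1}$.*

*Proof.* Suppose a functional $\beta$ on $\mathrm{SC}^{t+1}$ kills $\lambda^2\mathrm{SC}^{t-1}$ but not $\lambda\mathrm{SC}^t$. Choose $F=Z_\beta(\phi)$ with $\Phi F\ne0$.

Let $P_j$ be the standard parabolic with Levi $\mathrm{GL}_j\times G_{t+1-j}$. The Fourier expansion of $F$ is supported on semidefinite matrices, so its constant term along $P_j$ is computed by applying $\Phi^j$ to its translates. By (2), this constant term vanishes for $j\ge2$.

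Along $P_1$ it is nonzero and cuspidal on $G_t$, with constituents of type $V$. The factor $\mathrm{GL}_1$ acts on it by $\xi_V|\cdot|^{m/2}$. This follows from the Weil representation at the finite places and from the weight at infinity. Since $\delta_{P_1}^{1/2}=|\cdot|^{t+1}$, the only cuspidal exponent of $F$ along a proper parabolic is $-s_0$, where
$$s_0=t+1-m/2\ge1.$$

By Langlands' criterion, $F$ is square-integrable [MW, I.4.11]. Its noncuspidal part has cuspidal support in the maximal parabolic $P_1$, so it is a sum of residues of cuspidal Eisenstein series for $P_1$ [MW, V.3]. Comparing exponents, the series induced from $\chi_V|\cdot|^s\otimes\pi$ has a pole at $s_0$ for some $\pi$ of type $V$.

By (A3), $\pi$ comes from a space with character $\chi_V$ and dimension at most $2t+2-2s_0=m$. This contradicts Lemma 3.1. ∎

For cusp forms the pole must be found in another way, and it may occur for a character other than $\chi_V$. The next lemma will exclude this.

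**Lemma 3.3.** *Let $W$ be a quadratic space over $\mathbb Q_p$ of even dimension at most $2r$. If $\mathcal S(W^r)$ contains a nonzero $\mathrm{Sp}_{2r}(\mathbb Z_p)$-fixed vector $\phi$, then $\chi_W$ is unramified.*

*Proof.* The Jacquet module of $\mathcal S(W^r)$ along the Siegel parabolic is given by restriction to the cone $\{Q(x)=0\}$. Suppose $\phi$ vanishes on this cone. By the Iwasawa decomposition, so do all its translates. By exactness, the representation generated by $\phi$ then has zero Jacquet module. This is impossible, because it has an irreducible spherical quotient, and such a quotient embeds in a principal series.

So $\phi(x)\ne0$ for some $x$ with totally isotropic span. We may assume $\chi_W\ne1$. Then this span has dimension less than $\dim W/2\le r$, so $xv=0$ for some primitive column vector $v\in\mathbb Z_p^r$.

Choose an integral row vector $w$ with $wv=1$. For a unit $\epsilon$, the matrix $a=1+(\epsilon-1)vw$ lies in $\mathrm{GL}_r(\mathbb Z_p)$, fixes $x$, and has determinant $\epsilon$. Invariance of $\phi$ gives $\chi_W(\epsilon)=1$. ∎

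**Proposition 3.4.** *Let $L\subset V$ be primitive in an even unimodular lattice $\Lambda$ of rank $N$. Suppose*
$$r\le n,\qquad 4r\ge3n+5,\qquad N\le2r+2.$$
*Then every Heegner cycle $Z(T,\phi_\mu)$ of codimension $r$ lies in $\lambda\mathrm{SC}^{r-1}$.*

*Proof.* Otherwise choose $\beta$ killing $\lambda\mathrm{SC}^{r-1}$ but not this cycle. Then $Z_\beta$ has cuspidal image. Projecting to a constituent, we obtain $\pi$ of type $V$ and an equivariant map $\mathcal S(V_f^r)\to\pi$ which is nonzero on $\phi_\mu$.

*Step 1: $\pi$ comes from a rational space.* Put $b=2r+1-m$. The hypothesis $4r\ge3n+5$ says that $3b>2r+1$. In particular $2r\ge m$.

Write the parameter of $\pi$ as in (A4), and put $\tau_i'=\tau_i\otimes\chi_V$. By (A1), for almost all $p$,
$$p^{(b-1)/2}=\alpha p^j$$
for some $i$, some $\alpha\in c(\tau'_{i,p})$ and some $p^j\in[b_i]$. Here $j\in\frac12\mathbb Z$ and $p^{-1/2}<|\alpha|<p^{1/2}$. Hence $j=(b-1)/2$, $\alpha=1$ and $b_i\ge b$.

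The isobaric sum $\rho=\boxplus_{b_i\ge b}\,\tau'_i$ therefore has $1$ as a Satake eigenvalue at almost every prime. Its rank is at most $(2r+1)/b<3$. If the rank is one, then $\rho=1$. If it is two and the central character is $\omega$, the parameters are $\{1,\omega(p)\}$, so $\rho=1\boxplus\omega$.

Thus all $\tau_i'$ with $b_i\ge b$ are quadratic characters, and one of them is trivial. Choose $\eta=\tau_i'$ with $b_i$ maximal, taking $\eta=1$ if possible. By Lemma 2.1, $\pi$ comes from a rational space $W$ with
$$\xi_W=\eta\,\xi_V,\qquad \dim W\le2r+1-b_i\le m.$$
Lemma 3.1 forces $\eta\ne1$. By our choice, $b_i>b$, and parity gives $\dim W\le m-2$.

*Step 2: $\eta$ is unramified at every prime.* Let $M=L^\perp\subset\Lambda$, put $V''=M\otimes\mathbb Q$, and fix $p$. The characteristic function of $\Lambda_p^r$ is $\mathrm{Sp}_{2r}(\mathbb Z_p)$-invariant. It decomposes as
$$1_{\Lambda_p^r}=\sum_{\nu\in(L_p^\vee/L_p)^r}1_{\nu+L_p^r}\otimes1_{\nu'+M_p^r},$$
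where $\nu\mapsto\nu'$ is the gluing isomorphism of discriminant groups. The second factors are linearly independent.

There is an equivariant map $\mathcal S(V_p^r)\to\pi_p$ which is nonzero on the $p$-component of $\phi_\mu$. The image of $1_{\Lambda_p^r}$ is thus a nonzero invariant vector in $\pi_p\otimes\mathcal S((V''_p)^r)$.

This representation is also a quotient of $\mathcal S((W_p\oplus V''_p)^r)$. Taking invariants under a compact open subgroup is exact, so the latter space has a nonzero invariant vector. Now $W\oplus V''$ has even dimension at most $N-2\le2r$. Its character is $\eta\,\xi_V\xi_{V''}=\eta$, because $\Lambda$ is even unimodular. By Lemma 3.3, $\eta$ is unramified at $p$.

A quadratic Hecke character of $\mathbb Q$ unramified at all primes is trivial. This contradicts Step 1. ∎

Apply Proposition 3.4 once, and then Proposition 3.2 for $t=r-1,\dots,\lceil m/2\rceil$. We obtain:

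**Theorem 3.5.** *Under the hypotheses of Proposition 3.4, every Heegner cycle of codimension $r$ lies in $\lambda^{r-\lceil n/2\rceil}\mathrm{SC}^{\lceil n/2\rceil}$. Thus, with $e=n-r$, it is a linear combination of classes $\lambda^{z-e}Z$, where $Z$ is special of dimension $z\ge\lfloor n/2\rfloor$.*

## 4. Special divisors

The boundary of the Baily–Borel compactification $\overline X_K$ has dimension at most one, and $\lambda$ extends to an ample class. For $j\ge2$ we therefore have $\mathrm{CH}_j(X_K)=\mathrm{CH}_j(\overline X_K)$. On this group define
$$\deg\alpha=\frac{\int_{\overline X_K}\lambda^j\cap\alpha}{\int_{\overline X_K}\lambda^n}.$$
This is independent of the level and Hecke invariant. A pushforward $i_*$ multiplies it by a positive constant. Since $\deg\lambda^{n-2}=1$, we have $\lambda^{n-2}\ne0$, and the same argument applies on each component.

For $n\ge4$ we get an invariant Hermitian form on $\mathrm{SC}^1$,
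$$h(E,E')=\deg(E\cdot\overline{E'}),$$
where the bar conjugates the coefficients. The orthogonal complement of $\lambda$ is $\ker(\deg)$.

**Lemma 4.1.** *Let $n\ge4$. Then $h$ is negative definite on $\lambda^\perp$, and there is an orthogonal decomposition*
$$\mathrm{SC}^1=\mathbb C\lambda\oplus\bigoplus_\pi\sigma_\pi .$$
*The nonzero $\sigma_\pi$ are irreducible, admissible, nontrivial and pairwise nonisomorphic $\mathrm{SO}(V_f)$-modules.*

*Proof.* By property (T), $H^1(X_K,\mathbb Q)=0$. Hence $\mathrm{Pic}(X_K)_{\mathbb Q}$ injects into $H^2(X_K,\mathbb Q)$, and $\mathrm{SC}^1$ is admissible.

Let $\Sigma$ be the intersection of $n-2$ general divisors in a very ample multiple of $\lambda$. It is a smooth projective surface contained in $X_K$. By the Lefschetz theorem for quasi-projective varieties [GM], $H^2(X_K,\mathbb Q)$ injects into $H^2(\Sigma,\mathbb Q)$.

On the canonical model, $\lambda$ and the special cycles are defined over $\mathbb Q$, and Galois permutes the connected components transitively [Ku2]. So a class in $\lambda^\perp$ has degree zero on every component. Definiteness now follows from the Hodge index theorem on $\Sigma$. In particular $\mathrm{SC}^1$ is semisimple.

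By construction $\sigma_\pi$ is a quotient of $\bigotimes'_p\Theta(\pi_p)$. The radical of $\Theta(\pi_p)$ is the same for $\mathrm O(V_p)$ and for its index two subgroup $\mathrm{SO}(V_p)$. By semisimplicity and (A1), $\sigma_\pi$ is a quotient of $\bigotimes'_p\theta(\pi_p)$.

By (A2), $\theta(\pi_p)\otimes\det$ does not occur in the correspondence with $G_1$. Hence $\theta(\pi_p)$ stays irreducible on $\mathrm{SO}(V_p)$, and this restriction determines $\pi_p$. With (A5), this shows that the nonzero $\sigma_\pi$ are irreducible and pairwise nonisomorphic.

At almost all primes their Satake eigenvalues have absolute value at most $p^{m/2-2}$. The trivial representation has the eigenvalue $p^{m/2-1}$, so they are nontrivial. The decomposition follows from (3), and orthogonality from Schur's lemma. ∎

Let $\mathbb H$ be the rational hyperbolic plane. By Meyer's theorem, if $n\ge5$ then
$$V=V_0\oplus\mathbb H^2,\qquad V_0\text{ positive definite of dimension }n-2.\tag{4}$$
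The next argument adapts the induction of van der Geer and Katsura.

**Proposition 4.2.** *If $n\ge3$ and $V$ has the form (4), then $\lambda^{n-1}=0$. In particular this holds whenever $n\ge5$.*

*Proof.* For $n=3$ the components are commensurable with $\mathcal A_2$. There, Igusa's cusp form $\chi_{10}$ shows that $\lambda$ is a multiple of the locus of products of elliptic curves. The class $\lambda$ vanishes on $\mathcal A_1\times\mathcal A_1$, so $\lambda^2=0$.

For $n\ge4$, take $0\ne x\in V_0$, and let $Z$ be the special divisor given by $x^\perp$. By induction, $\lambda^{n-2}Z=0$. Since $\deg Z>0$, Lemma 4.1 shows that $\lambda$ lies in the $\mathrm{SO}(V_f)$-module generated by $Z$. Hence $\lambda^{n-1}=0$. ∎

## 5. The socle

In this section $n\ge4$ and $V$ has the form (4). Call a genus one constituent $\pi$ *good for $V$* if
$$\sigma_\pi\ne0\qquad\text{and}\qquad\lambda^{n-3}\sigma_\pi=0 .$$
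Let $\mathcal G(V)$ be the sum of the good constituents. We will show that it is the whole space of cusp forms when $n\ge8$.

For $\phi_0\in\mathcal S(V_{0,f})$ and a harmonic quadratic form $P$ on $V_0$, put
$$\theta(\phi_0,P)=\sum_{x\in V_0}\phi_0(x)P(x)q^{Q(x)}.$$
This is a cusp form of weight $(n-2)/2+2=m/2$. These series span a $G_1(\mathbb A_f)$-submodule $\mathcal T(V_0)$.

Harmonic quadratic forms are spanned by the products
$$P(x)=(x,v_1)(x,v_2),\qquad v_1,v_2\in V_0,\quad(v_1,v_2)=0.\tag{5}$$
To see this, take an orthogonal basis $u_i$, and use the pairs $(u_i,u_j)$ and $(u_i+u_j,\ Q(u_j)u_i-Q(u_i)u_j)$ for $i\neq j$.

### 5.1. Fourfolds

**Proposition 5.1.** *If $n=4$, then $\mathcal T(V_0)\subset\mathcal G(V)$.*

*Proof. Step 1: $\sigma_\pi\ne0$ for $\pi\subset\mathcal T(V_0)$.* It suffices to realize each $\theta(\phi_0,P)$, with $P$ as in (5), in the form $Z_\beta(\phi)$. The following is a version of the local Chern class computation of Bruinier and Freitag [BF].

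Let $e_1,f_1,e_2,f_2$ be hyperbolic pairs in $\mathbb H^2$. A component of the period domain consists of the lines spanned by
$$z=f_1+\tau f_2+w-\tau'e_2+(\tau\tau'-Q(w))e_1,$$
with $w\in V_0\otimes\mathbb C$, $\operatorname{Im}\tau>0$ and $\operatorname{Im}\tau\operatorname{Im}\tau'>Q(\operatorname{Im}w)$.

The Eichler transvections attached to $(e_1,s_1v_1)$ and $(e_2,s_2v_2)$ commute, because $(v_1,v_2)=0$. Their product fixes $\tau$ and sends $w$ to $w+s_1v_1+s_2\tau v_2$. For sufficiently divisible $k$, the orbit of a point defines a map from the torus $(\mathbb R/k\mathbb Z)^2$ to $X_K$. Let $\beta$ be $k^{-2}$ times the evaluation of the first Chern class on this torus. It is independent of $k$, $K$ and the base point. The section $z$ is invariant, so $\beta(\lambda)=0$.

Fix $T>0$ and $\phi$. Take $w$ generic and $\operatorname{Im}\tau'$ large. A vector $x$ with $Q(x)=T$ and $x\perp z$ has bounded norm for the positive definite majorant attached to $z$. The majorant norms of $e_1$ and $e_2$ tend to zero as $\operatorname{Im}\tau'\to\infty$, uniformly on the torus. Since $x$ lies in a fixed lattice, only vectors orthogonal to $e_1$ and $e_2$ contribute to $\beta(Z(T,\phi))$.

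For $x=x_0+a_1e_1+a_2e_2$ with $x_0\in V_0$, the intersection of $x^\perp$ with the orbit is given by
$$(x_0,w)+\big(a_1+s_1(x_0,v_1)\big)+\tau\big(a_2+s_2(x_0,v_2)\big)=0.$$
The weighted and signed number of solutions, per unit area in $(s_1,s_2)$, is $P(x_0)\phi_0(x_0)$, where
$$\phi_0(x_0)=\int_{\mathbb A_f^2}\phi(x_0+a_1e_1+a_2e_2)\,da_1\,da_2 .$$
Thus $Z_\beta(\phi)=\theta(\phi_0,P)$. Every $\phi_0$ arises in this way.

*Step 2: $\lambda\sigma_\pi=0$ for $\pi\subset\mathcal T(V_0)$.* Identify $V_0\otimes\mathbb R$ conformally with $\mathbb C$. The harmonic quadratic forms are spanned by $x^2$ and $\bar x^2$, so by symmetry it suffices to treat $P=x^2$. Given a functional $\beta$ on $\mathrm{SC}^2$, we must show that
$$B(\phi\otimes\overline{\phi_0})=\langle Z_{\beta\lambda}(\phi),\theta(\phi_0,P)\rangle$$
vanishes identically.

This is an $\mathrm{SL}_2(\widehat{\mathbb Z})$-invariant functional on $\mathcal S(W_f)$, where $W=V\oplus(-V_0)\cong\mathbb H^4$. It is therefore determined by its values on invariant vectors.

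If a discriminant form has a self-dual isotropic subgroup, the invariants of its Weil representation are spanned by the characteristic functions of such subgroups ([NRS, Theorem 5.5.7]; see [Bi]). Apply this to $k^{-1}\Lambda_0/k\Lambda_0$ for all $k$, with $\Lambda_0\subset W$ even unimodular. We are reduced to proving $B(1_{\widehat\Lambda})=0$ for each even unimodular lattice $\Lambda\subset W$.

Pass to genus two, and write
$$1_{\widehat\Lambda^2}=\sum_j\phi_j\otimes\overline{\phi_{0,j}},\qquad \phi_j\in\mathcal S(V_f^2),\quad\phi_{0,j}\in\mathcal S(V_{0,f}^2).$$
In coordinates $\left(\begin{smallmatrix}\tau_1&\zeta\\ \zeta&\tau_2\end{smallmatrix}\right)$ on the Siegel upper half-space, define
$$\alpha_j=Z_\beta(\phi_j)\,d\tau_1\wedge d\zeta\wedge d\tau_2,$$
$$\vartheta_j=\sum_{x\in V_0^2}\phi_{0,j}(x)\,q^{Q(x)}\,(x_1\,d\tau_1+x_2\,d\zeta)\wedge(x_1\,d\zeta+x_2\,d\tau_2).$$
The series $Z_\beta(\phi_j)$ has weight $3$, which is the weight of a 3-form. The coefficients $x_1^2,x_1x_2,x_2^2$ in $\vartheta_j$ are pluriharmonic. So $\vartheta_j$ is a theta series of weight $\det\otimes\mathrm{Sym}^2$, which is the weight of a 2-form. Both constructions are thus equivariant. Since $1_{\widehat\Lambda^2}$ is invariant, the tensor $\sum_j\alpha_j\otimes\overline{\vartheta_j}$ is $\mathrm{Sp}_4(\mathbb Z)$-invariant.

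Choose a principal level $k\ge3$ at which all these forms are defined, and let $Y$ be Igusa's smooth compactification of $\mathcal A_2(k)$ [Ig]. Its boundary has normal crossings. The boundary components are elliptic modular surfaces, permuted transitively by $\mathrm{Sp}_4(\mathbb Z)$.

The standard component $D_0$ has local equation $e^{2\pi i\tau_2/k}=0$. The Fourier expansions show that $\alpha_j$ has at most a logarithmic pole along $D_0$. They also show that $\vartheta_j$ is regular there, since each term containing $d\tau_2$ has $x_2\neq0$. By equivariance the same holds along every component. So $\alpha_j$ is a logarithmic form on $Y$, and $\vartheta_j$ is holomorphic on $Y$, hence closed.

Stokes' theorem, applied to $\alpha_j\wedge\overline{\vartheta_j}$, gives
$$\sum_D\sum_j\int_D\operatorname{Res}_D\alpha_j\wedge\overline{\vartheta_j}=0,$$
where $D$ runs over the boundary components. By invariance the inner sum is independent of $D$. It therefore vanishes for $D_0$.

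By (2), there is a constant $c\ne0$, independent of $j$, with
$$\operatorname{Res}_{D_0}\alpha_j=c\,Z_{\beta\lambda}(\phi_j(\cdot,0))\,d\tau_1\wedge d\zeta,\qquad
\vartheta_j|_{D_0}=\theta(\phi_{0,j}(\cdot,0),P)\,d\tau_1\wedge d\zeta .$$
Integration over the elliptic fibres contributes a constant times $\operatorname{Im}\tau_1$, and leaves the Petersson product in weight $3$. Since $1_{\widehat\Lambda^2}(\cdot,0)=1_{\widehat\Lambda}$, the inner sum for $D_0$ is a nonzero multiple of $B(1_{\widehat\Lambda})$. Hence $B(1_{\widehat\Lambda})=0$. ∎

### 5.2. Increasing the dimension

**Lemma 5.2.** *If $n\ge5$, no nonzero $\sigma_\pi\subset\mathrm{SC}^1$ is a subquotient of $\mathrm{SC}^2/\lambda\mathrm{SC}^1$.*

*Proof.* Let $\Pi$ be generated by a holomorphic cusp form of genus two. Suppose some $b_i\ge4$ in its parameter. Then $n_i=1$, and by Lemma 2.1, $\Pi$ comes from a space of dimension at most one. It then has no Fourier coefficients of rank two, which is impossible for a nonzero holomorphic cusp form.

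So all $b_i\le3$, and $b_i=3$ forces $n_i=1$. By (A4), the entries of $c(\Pi_p)$ have absolute value at most $p$ for almost all $p$.

By (3), any vector of $\mathrm{SC}^2/\lambda\mathrm{SC}^1$ is a finite sum of vectors from the modules $\sigma_\Pi$. At almost all primes where $V_p$ is split, these summands are Hecke eigenvectors with parameters $\chi_V(p)c(\Pi_p)\cup[m-5]$. Since $m\ge7$, all entries have absolute value at most
$$\max(p,\,p^{m/2-3})<p^{m/2-2}.$$
But the parameter of $\sigma_\pi$ contains $[m-3]$, and hence $p^{m/2-2}$. So no such vector can have nonzero image in a subquotient isomorphic to $\sigma_\pi$. ∎

**Proposition 5.3.** *Let $n\ge5$ and $V=V'\oplus W$, with $W\subset V_0$ a line. Then for every $\phi_W\in\mathcal S(W_f)$,*
$$\mathcal G(V')\cdot\theta(\phi_W)\subset\mathcal G(V).$$

*Proof.* Let $\pi'$ be good for $V'$, and let $g'\in\pi'$. Suppose $\langle g'\theta(\phi_W),g\rangle\ne0$ for some $g$ in a constituent $\pi$. We must show that $\pi$ is good for $V$.

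Choose $0\ne E'\in\sigma_{\pi'}$. By Lemma 4.1, the equivariant map $\phi'\mapsto h(Z(\phi'),E')$ is nonzero. Its values are cuspidal and orthogonal to every constituent other than $\pi'$. Its image is therefore $\pi'$, and we can choose $\phi'$ mapping to $g'$.

Put $E=\langle Z(\phi'\otimes\phi_W),g\rangle\in\sigma_\pi$. By (1),
$$h(i^*E,E')=\langle g'\theta(\phi_W),g\rangle\ne0.$$
In particular $\sigma_\pi\ne0$. Choose levels at which $E$ and $E'$ are defined. The projection formula gives $\deg(i_*E'\cdot\overline E)\neq0$. This degree is defined because $n-3\ge2$.

Let $\mathcal N$ be the kernel of $\lambda^{n-4}$ on $\mathrm{SC}^2(V)$. Since $\pi'$ is good, $i_*E'\in\mathcal N$. The invariant pairing
$$\mathcal N\times\sigma_\pi\to\mathbb C,\qquad(z,E)\mapsto\deg(z\cdot\overline E)$$
is thus nonzero. As $\sigma_\pi$ is irreducible, admissible and unitary, it is a quotient of $\mathcal N$.

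By Lemma 5.2, this quotient map is nonzero on $\mathcal N\cap\lambda\mathrm{SC}^1$. That intersection is the image under $\lambda$ of
$$\mathcal K=\ker\big(\lambda^{n-3}:\mathrm{SC}^1\to\mathrm{SC}^{n-2}\big).$$
So $\sigma_\pi$ is a quotient of $\mathcal K$. Since $\mathrm{SC}^1$ is semisimple and multiplicity-free, $\sigma_\pi\subset\mathcal K$. ∎

### 5.3. Theta series span

The next lemma is a case of the classical basis problem. We prove it by Rallis's method, since we need all levels and both parities.

**Lemma 5.4.** *If $m_0=\dim V_0\ge6$, then $\mathcal T(V_0)$ contains every cusp form of weight $m_0/2+2$.*

*Proof.* It suffices to show that no constituent $\pi$ is orthogonal to $\mathcal T(V_0)$. Take factorizable $g\in\pi$ and $\varphi\in\mathcal S(V_0\otimes\mathbb A)$, with $\varphi_\infty=Pe^{-2\pi Q}$ for a nonzero harmonic quadratic form $P$. Write $\omega$ for the Weil representation.

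By the Rallis inner product formula [Ra2], the squared norm of the theta lift of $g$ to $\mathrm O(V_0)$ is a nonzero multiple of $\prod_vI_v$, where
$$I_v=\int_{\mathrm{SL}_2(\mathbb Q_v)}\langle\omega(y)\varphi_v,\varphi_v\rangle\,\overline{\langle\pi_v(y)g_v,g_v\rangle}\,dy.$$
The Siegel–Weil formula needed here is Weil's for $m_0>6$, and that of [KR1] for $m_0=6$.

On the double coset of $\mathrm{diag}(p^j,p^{-j})$, which has volume $O(p^{2j})$, the first matrix coefficient is $O(p^{-jm_0/2})$. So each $I_p$ converges absolutely. For unramified data, (A5) gives $I_p=1+O(p^{1-m_0/2})$. The product thus converges absolutely, and its factors are nonzero outside a finite set of places. It remains to choose data at those places with $I_v\ne0$.

At infinity, $\varphi_\infty$ and $g_\infty$ are lowest weight vectors of the same discrete series. Hence $I_\infty>0$.

At a prime $p$, write $V_{0,p}=\mathbb H\oplus W$. Since $\dim W\ge4$, $W$ represents every element of $\mathbb Q_p^\times$. The unipotent subgroup $\mathsf N\cong\mathbb Q_p$ acts nontrivially on $\pi_p$, because cusp forms have nonzero Fourier coefficients. Choose $g_p$ whose spectral measure $\nu$ for $\mathsf N$ is not concentrated at $0$.

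Choose $\varphi_W$ supported where $Q\ne0$. The pushforward of $|\varphi_W|^2dx$ under $Q$ has a density $\varrho\in C_c^\infty(\mathbb Q_p^\times)$, and we may arrange that $\int\varrho\,d\nu>0$. Let $J$ be a small compact open subgroup of $\mathrm{SL}_2(\mathbb Q_p)$ which, lifted to $G_1(\mathbb Q_p)$, fixes $g_p$ and $\varphi_W$.

After a partial Fourier transform, the Weil representation of $\mathbb H$ is the linear action on $\mathcal S(\mathbb Q_p^2)$. Let $\varphi_{\mathbb H}$ be the characteristic function of the $J$-orbit of a nonzero vector fixed by $\mathsf N$. For $\varphi_p=\varphi_{\mathbb H}\otimes\varphi_W$, the integral $I_p$ unfolds to a positive multiple of
$$\int_{\mathsf N}\langle\omega(u)\varphi_W,\varphi_W\rangle\,\overline{\langle\pi_p(u)g_p,g_p\rangle}\,du=\int\varrho\,d\nu>0.$$
The theta lift is therefore nonzero. So $g$ pairs nontrivially with the theta series of some $\mathrm O(V_0)(\mathbb A)$-translate of $\varphi$, and that series lies in $\mathcal T(V_0)$. ∎

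**Theorem 5.5.** *If $n\ge8$, then $\lambda^{n-3}\mathrm{SC}^1=\mathbb C\lambda^{n-2}$. Moreover, $\lambda^{z-2}Z\in\mathbb C\lambda^{n-2}$ for every special cycle $Z$ of dimension $z\ge7$.*

*Proof.* Let $P\neq0$ be as in (5), and extend $v_1,v_2$ to an orthogonal basis of $V_0$. Then $\theta(\phi_0,P)$ is a sum of products of a series in $\mathcal T(\langle v_1,v_2\rangle)$ with unary theta series. Propositions 5.1 and 5.3 give $\mathcal T(V_0)\subset\mathcal G(V)$. By Lemma 5.4, every $\pi$ is good. The first assertion follows from Lemma 4.1.

For the second, join the subspace defining $Z$ to $V$ by a flag of subspaces of signatures $(j,2)$, for $z\le j\le n$. By the first assertion in dimension $j+1\ge8$, each successive pushforward sends $\lambda^{j-2}$ to a multiple of $\lambda^{j-1}$. Hecke translations fix $\lambda$. ∎

## 6. Proofs of the main theorems

**Proof of Theorem B.** Let $r=n-e$, with $e\in\{0,1\}$ in case 1 and $e=2$ in case 2. The hypotheses give $4r\ge3n+5$ and $N\le2r+2$. By Theorem 3.5, each Heegner cycle of codimension $r$ is a combination of classes
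$$\lambda^{z-e}Z=i_*\lambda^{z-e},\qquad z=\dim Z\ge\lfloor n/2\rfloor.$$
In case 1 we have $z\ge5$, and these classes vanish by Proposition 4.2. In case 2 we have $z\ge7$, and they are multiples of $\lambda^{n-2}$ by Theorem 5.5.

Restrict these identities to the identity component of $X_K$ for small $K$. It is a finite cover of $X_L$. Pullback to it is injective on rational Chow groups, as is extension of scalars to $\mathbb C$. So the identities hold on $X_L$ with rational coefficients. Finally, $\lambda^{n-2}\ne0$ by §4. ∎

**Proof of Theorem A.** A lattice $\Gamma$ of rank at most $9$ has a primitive embedding in the K3 lattice $\Lambda_{K3}$, unique up to isometry, and its complement splits off a hyperbolic plane [Ni]. Put $L=\Gamma^\perp(-1)$. Then $\mathcal F_\Gamma=X_L$, with $n=d$ and $N=22$.

Let $\Gamma\subset\Gamma'$ be a primitive extension of corank $r$, and lift a basis of $\Gamma'/\Gamma$ to $\Gamma'$. By orthogonal projection, the embeddings $\Gamma'\to\Lambda_{K3}$ extending that of $\Gamma$ correspond to tuples $x\in\mu+L^r$ with $Q(x)=T$. Here $T$ and $\mu$ are determined by $\Gamma'$ and the basis. Primitive embeddings correspond to tuples spanning a saturated sublattice of $L^\vee\cong\Lambda_{K3}/\Gamma$.

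Thus the Noether–Lefschetz cycle of $\Gamma'$ is a multiple of a primitive Heegner cycle. Möbius inversion over the finitely many overlattices of $\Gamma'$ expresses it through the cycles $Z(T,\phi_\mu)$; see also [LY, §3]. By the theorem of Pandharipande and Yin,
$$\mathbb Q[\lambda]\subset\mathsf R^*(\mathcal F_\Gamma)\subset\mathrm{Heg}^*(X_L).$$
Part 1 of Theorem B applies when $d\ge11$, and part 2 when $d\ge14$. These are the ranks at most $9$ and at most $6$ respectively. ∎

**Proof of Theorem C.** Passing to a finite cover, we may assume $X$ is the quotient by a neat congruence subgroup $\Delta$ of $\mathrm{Spin}(V)(\mathbb Q)$.

As in [Pe], $W_{2n-4}H^{2n-4}(X)$ is the image of the intersection cohomology of the Baily–Borel compactification. By hard Lefschetz it is contained in $\lambda^{n-4}H^4(X)$.

Since $4<n/2$, the theorem of Bergeron, Li, Millson and Mœglin [BLMM] applies. It says that $H^4(X,\mathbb Q)$ is spanned by the classes $\lambda^{2-j}[Y]$, where $Y$ is an irreducible special subvariety of codimension $j\le2$.

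Let $Y$ be defined by $x\in V^j$, and put $T=Q(x)$. By strong approximation, the closure of $\Delta x$ is compact and open in $\{y\in V_f^j:Q(y)=T\}$, and its set of rational points is $\Delta x$. Choose $\phi$ restricting to the characteristic function of this closure. On a finite cover of $X$, the pullback of $Y$ is then proportional to the restriction of $Z(T,\phi)$.

It therefore suffices to know that $\lambda^{n-4}\mathrm{SC}^2=\mathbb C\lambda^{n-2}$. This is Theorem 5.5, since $n-2\ge7$. Finally, $\lambda^{n-2}$ is nonzero in cohomology: it has positive degree on the intersection of two general hyperplane sections of the compactification, which is a complete subvariety of $X$. ∎
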